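\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\title{Dimension-free approximate diagonalisation\\ with exponent $8/3+\varepsilon$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every complex square matrix of norm at most one is within
distance $\delta$ of a matrix whose eigenbasis condition number is at most
$C_\varepsilon\delta^{-8/3-\varepsilon}$. Here $\varepsilon>0$ is arbitrary,
and $C_\varepsilon$ does not depend on the order of the matrix. This answers
a question asked by Davidson, Herrero and Salinas in 1989, with a polynomial
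bound. We first maximise an average of the logarithmic modulus of the
characteristic polynomial, less a quadratic penalty. Jensen's formula bounds
the trace norms of compressions of the resolvent at the maximiser. These
bounds split the matrix into blocks that occupy narrow vertical strips. We
then open gaps between the strips and contract each strip to a line. The
perturbations used for this purpose are triangular, or nearly so, with
respect to the singular subspaces of the similarity. They therefore remain
small in the original coordinates.
\end{abstract}

\section{Introduction}

A defective matrix of large order can be close to a matrix with a well
conditioned eigenbasis. Let $B_t$ be the nilpotent Jordan block of order $n$
with one additional entry,
\[
 B_t=\begin{pmatrix}0&1&&\\&\ddots&\ddots&\\&&0&1\\t&&&0\end{pmatrix},
 \qquad 0<t<1.
\]
Conjugation by $\operatorname{diag}(1,t^{1/n},\ldots,t^{(n-1)/n})$ turns $B_t$
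into a multiple of a unitary matrix. A perturbation of norm $t$ has thus
produced an eigenbasis with condition number below $1/t$, whatever the value
of $n$. Does every matrix of norm at most one admit a bound that depends only
on the size of the perturbation? Theorem~\ref{thm:main} shows that it does,
and that a small power suffices.

Davies~\cite{davies} showed that a perturbation of norm $\delta$ can reduce the
eigenbasis condition number to $(n/\delta)^{(n-1)/2}$. Banks, Kulkarni,
Mukherjee and Srivastava~\cite{bkms} improved this to $4n^{3/2}(1+1/\delta)$
by adding a complex Gaussian matrix. Real perturbations are treated
in~\cite{bgks,jss}. Colbrook~\cite{colbrook} gave a deterministic algorithm
whose bound is polynomial in $n/\delta$ and also controls the eigenvalue gap.
All these bounds grow with $n$. For Gaussian perturbations this is
unavoidable, since the eigenvalues of a Gaussian matrix have condition numbers
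of order $\sqrt n$~\cite{bd}.

Davidson, Herrero and Salinas~\cite{dhs} asked whether there is a bound that
is independent of $n$. Their question is restated in~\cite[Section~5]{bkms}.

\subsection{Main result and notation}

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator,
Frobenius and trace norms. For invertible $S$, put
$\kappa_2(S)=\|S\|\|S^{-1}\|$. The eigenbasis condition number $\kappa_V(B)$
is the infimum of $\kappa_2(S)$ over those $S$ for which $S^{-1}BS$ is
diagonal. It is unchanged if $S^{-1}BS$ is only required to be normal.

\begin{theorem}[Dimension-free approximate diagonalisation]\label{thm:main}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ with the
following property. If $n\ge1$, $A\in\mathbb C^{n\times n}$, $\|A\|\le1$ and
$0<\delta<1$, then there is a diagonalisable matrix $B$ such that
\[
 \|A-B\|\le\delta,\qquad \kappa_V(B)\le C_\varepsilon\,\delta^{-8/3-\varepsilon}.
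\]
\end{theorem}

Davies measured the error in evaluating a matrix function by approximate
diagonalisation at working precision $u\in(0,1)$. Taking $\delta=u^{3/11}$
bounds his measure in all dimensions at once:
\[
 \inf_B\bigl(u\,\kappa_V(B)+\|A-B\|\bigr)\le(1+C_\varepsilon)\,u^{3/11-\varepsilon}.
\]
The theorem can also be applied to each summand of a bounded direct sum of
matrices. Every such operator is therefore a norm limit of operators, with the
same block structure, that are similar to normal operators.

We do not determine the optimal exponent. Jordan blocks show that it is at
least one~\cite[Section~4]{bkms}. The proof uses a global maximiser of a
nonconcave function, and we do not claim an efficient algorithm for finding $B$.

Throughout, $\re M=(M+M^*)/2$ and $\im M=(M-M^*)/(2i)$. The symbol $\preceq$
is the order on Hermitian matrices, and a scalar also stands for the
corresponding multiple of the identity. The singular values of $M$ are
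$s_1(M)\ge s_2(M)\ge\cdots$, continued by zeros. We fix an integer $m\ge20$
and put
\[
 L=\log(1/\delta),\qquad \Lambda=\delta^{-3/m}.
\]
The letters $C$ and $c$, with or without subscripts, denote positive constants
that depend only on $m$. Without a subscript they may change from line to
line. In the proofs, $\delta$ is sufficiently small in terms of $m$. No
constant or threshold depends on $n$ or $A$.

\subsection{Proof strategy}

We work with a nearby matrix in the form $STS^{-1}$, where $T$ is block
diagonal and the numerical ranges of its blocks lie in different vertical
strips. The aim is to shrink every strip to a line, which makes $T$ normal.

The first such form has touching strips of width $\delta$ and
$\kappa_2(S)\le CL^2\delta^{-2}$. It comes from a maximiser of a penalised
logarithmic determinant. The technique of subtracting a squared Frobenius norm
from a logarithmic potential, and averaging over a circle of rank-one
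perturbations by Jensen's formula, is used for the discriminant
in~\cite{colbrook}. We apply it to the characteristic polynomial. We also
average over Gaussian perturbations of every rank, which gives the trace norm
estimate required by Paulsen's similarity theorem. Making the resolvent
integrable by a small perturbation is also the first step of Haagerup and
Schultz~\cite{hs}. Removing the spectrum from prescribed regions is a step in
the proof of Lin's theorem by Friis and R{\o}rdam~\cite{fr}.

A general perturbation of $T$ is magnified by $\kappa_2(S)$ in the original
coordinates. We avoid this loss by sorting the singular values of $S$ into $m$
levels and using perturbations that do not raise the level by much. An explicit
perturbation of this kind opens gaps of width $c\delta^{5/3}$ at a logarithmic
cost in the condition number. A second construction widens the gaps, at a cost
nearly proportional to the factor by which they grow. Growth from
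$\delta^{5/3}$ to almost $\delta$ thus costs about $\delta^{-2/3}$, which
accounts for the exponent $2+2/3$. A continuity argument completes the
contraction.

\subsection{Outline}

Section~\ref{sec:similarity} gives two criteria for splitting a matrix into
strips. Section~\ref{sec:potential} studies the penalised determinant.
Section~\ref{sec:first} introduces the levels and opens the first gaps, and
Section~\ref{sec:widen} widens them. Section~\ref{sec:final} contracts the
strips and proves Theorem~\ref{thm:main}.

\section{Separated matrices and similarity}\label{sec:similarity}

Let $h>0$ and $0\le g\le h/2$. A matrix $T$ is \emph{$(h,g)$-separated} if it is
an orthogonal direct sum $\bigoplus_{k\in\mathbb Z}T_k$, with empty blocks
allowed, such that
\[
 kh+g\preceq\re T_k\preceq(k+1)h-g.
\]
If $g=h/2$, every $\re T_k$ is scalar and $T$ is normal. An
\emph{$(h,g)$-model} is a pair $(S,T)$ with $S$ invertible and $T$
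$(h,g)$-separated. Its \emph{error} is $\|STS^{-1}-A\|$ and its
\emph{condition} is $\kappa_2(S)$.

For $g<h/2$, define
\[
 \Omega(h,g)=\bigcup_{k\in\mathbb Z}\{z:kh+g<\re z<(k+1)h-g\}.
\]
Suppose that the spectrum of $T$ lies in $\Omega=\Omega(h,g)$. Let
$K_\Omega(T)$ be the supremum of the norms of the block matrices
$f(T)=(f_{ij}(T))$, where $f$ ranges over holomorphic functions from $\Omega$
to square matrices of any order with $\sup\|f\|\le1$.

We use two published results. Paulsen's theorem~\cite[Theorem~9.1]{paulsen}
states that if $\pi$ is a unital completely bounded representation of a unital
operator algebra, then $S^{-1}\pi(\cdot)S$ is completely contractive for some
$S$ with $\kappa_2(S)=\|\pi\|_{\rm cb}$. Crouzeix's theorem~\cite{crouzeix}
states that $\|f(M)\|\le11.08\sup\|f\|$ for every matrix $M$ and every
matrix-valued $f$ holomorphic near the numerical range of $M$, where the
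supremum is over that range.

\begin{lemma}[Similarity to a separated matrix]\label{lem:paulsen}
If the spectrum of $T$ lies in $\Omega=\Omega(h,g)$, then $S^{-1}TS$ is
$(h,g)$-separated for some $S$ with $\kappa_2(S)\le K_\Omega(T)$.
\end{lemma}
\begin{proof}
Apply Paulsen's theorem to $f\mapsto f(T)$ on $H^\infty(\Omega)$. After the
similarity, the indicator functions of the strips give contractive
idempotents. These are orthogonal projections, and they define the blocks
$T_k$. For $t\ge0$, the functions $e^{-t(z-kh-g)}$ and $e^{t(z-(k+1)h+g)}$ are
bounded by one on the $k$th strip. Their values at $T_k$ are contractions.
Differentiating at $t=0$ gives the bounds on $\re T_k$.
\end{proof}

We estimate $K_\Omega$ by Cauchy's formula, with nontangential boundary values
on $\partial\Omega$. Regard unit vectors $(u_j)$ and $(w_i)$ of
$(\mathbb C^n)^p$ as the columns of matrices $U$ and $W$, so that
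$\|U\|_F=\|W\|_F=1$. If $\|f(z)\|\le1$, then for every matrix $M$,
\begin{equation}\label{eq:pairing}
 \Bigl|\sum_{i,j}f_{ij}(z)\,w_i^*Mu_j\Bigr|\le\|W^*MU\|_1.
\end{equation}
The next criterion uses the square-integral estimate that underlies Kato's
theory of smooth perturbations~\cite{kato}.

\begin{lemma}[Perturbation of a direct sum]\label{lem:perturb}
Let $\Omega=\Omega(h,g)$ with $h\ge\delta$ and $0<g<h/2$. Let $T_0$ be an
orthogonal direct sum of blocks, each with numerical range in $\Omega$. For
$z\notin\Omega$, let $\Delta_z$ act on each block as the scalar
$\min(h,d)^{1/2}$, where $d$ is the distance from the numerical range of the
block to the vertical line through $z$. Suppose that $T_0$ and $T=T_0+V$ have
their spectra in $\Omega\cap\{|\re z|\le5\}$, and that
\[
 \bigl\|\Delta_z^{-1}\bigl(V+V(z-T)^{-1}V\bigr)\Delta_z^{-1}\bigr\|\le w
 \qquad(z\in\partial\Omega).
\]
Then $K_\Omega(T)\le12+CwL$.
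\end{lemma}
\begin{proof}
Crouzeix's theorem, applied to each block, gives $K_\Omega(T_0)\le12$. The
resolvents $R=(z-T)^{-1}$ and $R_0=(z-T_0)^{-1}$ satisfy
$R-R_0=R_0(V+VRV)R_0$, which is $O(|z|^{-2})$ at infinity. Hence
$f(T)-f(T_0)$ is the Cauchy integral of $f\otimes(R-R_0)$ over the boundaries
of the strips that meet $\{|\re z|\le5\}$. These consist of at most $C/\delta$
lines. On them,
\[
 \|W^*(R-R_0)U\|_1\le w\,\|\Delta_zR_0^*W\|_F\,\|\Delta_zR_0U\|_F.
\]
If the numerical range of a block $M$ has distance $d$ from a vertical line,
then $(z-M)^{-1}$ on that line is the Laplace transform of a semigroup bounded
by $e^{-dt}$. Plancherel's theorem gives
$\int\|(z-M)^{-1}u\|^2|dz|\le\pi\|u\|^2/d$, and the same bound holds for the
adjoint. For a fixed block, the sum of $\min(h,d)/d$ over our lines is at most
$CL$. The result follows from \eqref{eq:pairing} and the Cauchy--Schwarz
inequality.
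\end{proof}

\section{The resolvent at a maximiser of a penalised determinant}
\label{sec:potential}

Let $\mathcal Q$ be the square $|\re z|,|\im z|\le3$, and let
$\Gamma=\{z\in\mathcal Q:\re z\in\delta\mathbb Z\}$. Let $\nu$ be $\delta$ times
arc length on $\Gamma$, so that $\nu(\Gamma)\le42$. Define
\[
 \Phi(B)=\int\log|\det(z-B)|\,d\nu(z)-\delta^{-2}\|B-A\|_F^2.
\]
The logarithmic potential of $\nu$ is continuous and grows logarithmically.
Thus $\Phi$ is continuous and tends to $-\infty$ as $\|B\|\to\infty$. In this
section $B$ is a global maximiser, and $R(z)=(z-B)^{-1}$.

Let $X$ be a random matrix with mean zero and finite second moment. Taking
expectations in $\Phi(B+X)\le\Phi(B)$ gives
\begin{equation}\label{eq:mean}
 \int\mathbb E\log|\det(I-R(z)X)|\,d\nu(z)\le\delta^{-2}\,\mathbb E\|X\|_F^2.
\end{equation}
The integrals may be interchanged because the integrand is bounded above by
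the integrable function $n\log(1+\|R\|)+n\log(1+\|X\|)$. We shall also use the
following consequence of integrating a distribution function. For $\psi\ge0$
and measurable $E\subset\Gamma$,
\begin{equation}\label{eq:layer}
 \nu\{\psi>s\}\le\alpha^2/s^2\ \text{ for all }s>0
 \quad\Longrightarrow\quad\int_E\psi\,d\nu\le2\alpha\sqrt{\nu(E)}.
\end{equation}

\begin{lemma}[Entries of the resolvent]\label{lem:entries}
For unit vectors $u,v$ and measurable $E\subset\Gamma$,
\begin{equation}\label{eq:entries}
 \int_E|v^*R(z)u|\,d\nu\le2e\,\delta^{-1}\sqrt{\nu(E)}.
\end{equation}
Moreover, $B$ has no eigenvalue on $\Gamma$, $\|B-A\|\le C\delta$, and
$\|R(z)\|\le C\delta^{-3}$ on $\Gamma$.
\end{lemma}
\begin{proof}
Take $X=te^{i\theta}uv^*$ with $\theta$ uniform. By Jensen's formula, the
integrand in \eqref{eq:mean} is $\log^+|t\,v^*Ru|$. The choice $t=e/s$ gives
\begin{equation}\label{eq:weak}
 \nu\{|v^*Ru|>s\}\le e^2/(\delta s)^2,
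\end{equation}
and \eqref{eq:entries} follows. At an eigenvalue on $\Gamma$, some $v^*Ru$
would have a pole. The left side of \eqref{eq:weak} would then be at least a
multiple of $1/s$ for large $s$, which is impossible. Consequently $\Phi$ is
differentiable at $B$. Its derivative vanishes, so
$2\delta^{-2}(B-A)^*=-\int R\,d\nu$. Now \eqref{eq:entries} gives
$\|B-A\|\le C\delta$.

Let $\mu=\max_\Gamma\|R\|=|v^*R(z_0)u|$, and suppose that $\mu\ge1$. By the
resolvent identity, $|v^*R(z)u|>\mu/2$ when $z\in\Gamma$ and
$|z-z_0|<1/(2\mu)$. Hence $\delta/(2\mu)\le4e^2/(\delta\mu)^2$, which is the
last assertion.
\end{proof}

Lemma~\ref{lem:paulsen} requires a bound for trace norms. We obtain it from
perturbations of higher rank, losing only logarithmic factors.

\begin{lemma}[Trace norms of the resolvent]\label{lem:trace}
If $\|U\|_F=\|W\|_F=1$, then $\int\|W^*R(z)U\|_1\,d\nu\le CL^2/\delta$.
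\end{lemma}
\begin{proof}
We begin with isometries $U_0$ and $W_0$ having $p$ and $q$ columns. Put
$M(z)=W_0^*R(z)U_0$. Let $G$ be a $p$-by-$q$ matrix of independent standard
complex Gaussian variables, and take $X=tU_0GW_0^*$. Then
$\det(I-RX)=\det(I-tMG)$ and $\mathbb E\|X\|_F^2=t^2pq$.

Fix $z$ and $j\le r=\min(p,q)$. By unitary invariance, we may take $M$ to be
diagonal with decreasing nonnegative entries. The function
$\log|\det(I-tMG)|$ is subharmonic in each entry of $G$. Its expectation does
not increase if we set to zero all entries outside the leading $j$-by-$j$ block
$G_j$. Next multiply $G_j$ by a uniform phase. The mean logarithmic modulus of
a polynomial on the unit circle is at least the logarithmic modulus of its
constant coefficient, and also that of its leading coefficient. Thus
\[
 \mathbb E\log|\det(I-tMG)|
 \ge\max\{0,\;j\log(t\,s_j(M))+\mathbb E\log|\det G_j|\}.
\]
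The variable $|\det G_j|^2$ is a product of gamma variables with shapes
$1,\ldots,j$. The one with shape $i$ has mean logarithm at least $\log i-1$.
Hence $\mathbb E\log|\det G_j|\ge\frac j2\log j-j$, and the right side above is
at least $j\log^+(t\sqrt j\,s_j(M)/e)$. With $t=e^2\sqrt j/s$, inequality
\eqref{eq:mean} gives
\[
 \nu\{j\,s_j(M)>s\}\le e^4pq/(\delta s)^2.
\]
By \eqref{eq:layer} and Lemma~\ref{lem:entries},
$\int s_j(M)\,d\nu\le C\min\{\delta^{-3},\sqrt{pq}/(j\delta)\}$. We may use
the first bound for $j\le\delta^2r$ and the second for the remaining indices,
or the first bound for all indices. This gives
\begin{equation}\label{eq:flat}
 \int\|M\|_1\,d\nu\le C\min\{L\delta^{-1}\sqrt{pq},\ \delta^{-3}\min(p,q)\}.
\end{equation}

For general $U$ and $W$, group the singular vectors by the index ranges
$[2^a,2^{a+1})$, $a\ge0$. Put $\xi_a=2^{a/2}s_{2^a}(U)$ and
$\eta_b=2^{b/2}s_{2^b}(W)$. Monotonicity of the singular values gives
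$\sum\xi_a^2\le2$ and $\sum\eta_b^2\le2$. Applying \eqref{eq:flat} to each pair
of groups, we find that
\[
 \int\|W^*RU\|_1\,d\nu\le
 C\sum_{a,b}\xi_a\eta_b\min\{L\delta^{-1},\ \delta^{-3}2^{-|a-b|/2}\}.
\]
The row and column sums of this kernel are at most $CL^2/\delta$, so Schur's
test finishes the proof.
\end{proof}

For a $(\delta,0)$-separated matrix and $x\in\delta\mathbb Z$, let $J_x$ equal
$I$ on the blocks with $k\delta\ge x$ and $-I$ on the others.

\begin{proposition}[The initial model]\label{prop:initial}
There is a $(\delta,0)$-model $(S,T)$ with error at most $C\delta$ and
condition at most $CL^2\delta^{-2}$. For $b>0$ and $x=\re z\in\delta\mathbb Z$,
it satisfies
\begin{equation}\label{eq:local}
 \bigl\|S\,b(T-z+bJ_x)^{-1}S^{-1}\bigr\|\le C(1+b^{1/2}\delta^{-3/2}).
\end{equation}
\end{proposition}
\begin{proof}
Since $\|B\|\le2$, we have $\|R\|\le1$ on $\partial\mathcal Q$. Apply Cauchy's
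formula to the rectangles into which $\Gamma$ divides $\mathcal Q$. Arc length
on $\Gamma$ is $\nu/\delta$, so \eqref{eq:pairing} and Lemma~\ref{lem:trace}
give $K_{\Omega(\delta,0)}(B)\le CL^2\delta^{-2}$. Lemma~\ref{lem:paulsen}
provides the model, with $B=STS^{-1}$.

The matrix in \eqref{eq:local} is $f(B)$, where $f(\zeta)=b/(\zeta-z\pm b)$ on
the half-plane $\pm\re(\zeta-z)>0$. Use Cauchy's formula on the parts of
$\mathcal Q$ in these two half-planes. Since $|f|\le1$, the boundary of
$\mathcal Q$ contributes at most $C$. On the dividing line,
$|f|\le\min(1,b/|\zeta-z|)$. By \eqref{eq:entries}, the integral of $|v^*Ru|$
with respect to arc length over a part of $\Gamma$ of length $l$ is at most
$Cl^{1/2}\delta^{-3/2}$. A dyadic decomposition about $z$ bounds the
contribution of the line by $C\sum_{j\ge0}2^{-j}(2^jb)^{1/2}\delta^{-3/2}$.
\end{proof}

\section{Levels and the first gaps}\label{sec:first}

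Suppose that $\kappa_2(S)<\delta^{-3}=\Lambda^m$. For $1\le\ell\le m$, let
$\Pi_\ell$ be the spectral projection of $\|S^{-1}\|(S^*S)^{1/2}$ for the
interval $[\Lambda^{\ell-1},\Lambda^\ell)$. These projections sum to $I$, and we
call them the \emph{levels} of $S$. Partial sums are denoted by $\Pi_{\le\ell}$
and $\Pi_{>\ell}$. A matrix $Y$ has \emph{height at most $r$} if
$\Pi_iY\Pi_j=0$ whenever $i-j>r$. The polar decomposition of $S$ gives
\begin{align}
 \|SYS^{-1}\|&\le m^2\Lambda^{r+1}\|Y\|
   &&\text{if $Y$ has height at most $r$},\label{eq:height}\\
 \|\Pi_{>\ell+r}Y\Pi_{\le\ell}\|&\le\Lambda^{-r}\|SYS^{-1}\|
   &&\text{for every $Y$}.\label{eq:converse}
\end{align}

For a separated matrix, let $J$ act as $(-1)^k$ on the $k$th block. Adding a
positive multiple of $J$ opens a gap at every second boundary between the
strips. However, $SJS^{-1}$ may be as large as $\kappa_2(S)$. The much smaller
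bound \eqref{eq:local} controls the action of $J$ on approximate eigenvectors.
This allows us to replace $J$ by a matrix of limited height.

\begin{proposition}[Gaps of width $\delta^{5/3}$]\label{prop:first}
There is a $(2\delta,c_0\delta^{5/3})$-model with error at most
$C\Lambda^3\delta$ and condition at most $CL^3\delta^{-2}$.
\end{proposition}
\begin{proof}
Let $(S,T)$ be the model of Proposition~\ref{prop:initial}, and put
$b=\delta^{5/3}$. Let $r$ be the least integer with
$\Lambda^r\ge\Lambda\delta^{-2/3}$. Define
\[
 Y=\sum_{\ell=1}^m5^\ell\,\Pi_{\le\ell+r}J\,\Pi_\ell.
\]
Then $\|Y\|\le5^{m+1}$ and $Y$ has height at most $r$. By \eqref{eq:height},
\begin{equation}\label{eq:firstcost}
 \|SYS^{-1}\|\le C\Lambda^3\delta^{-2/3}.
\end{equation}

Fix $z$ with $x=\re z\in2\delta\mathbb Z$. Let $v$ be a unit vector, and put
$\xi=\|(T-z)v\|/b$. Since $\re(J_x(T-z))\succeq0$, the matrix
$F=b(T-z+bJ_x)^{-1}$ is a contraction. The identity
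$J_xv=Fv+FJ_x(T-z)v/b$ gives $\|J_xv-Fv\|\le\xi$. The matrices $J$ and $J_x$
agree on the two blocks adjacent to the line $\re\zeta=x$. On every other
block, $\|(T_k-z)^{-1}\|\le1/\delta\le1/b$. Hence
\[
 \|(J-J_x)v\|\le2\xi,\qquad\|Jv-Fv\|\le3\xi.
\]
By \eqref{eq:local}, $\|SFS^{-1}\|\le C\delta^{-2/3}$. Put
$\alpha_\ell=\|\Pi_{>\ell}v\|$ and $\beta_\ell=\|\Pi_\ell v\|$. Then
\eqref{eq:converse} yields
\[
 \|\Pi_{>\ell+r}Jv\|\le\alpha_\ell+\xi',\qquad\xi'=3\xi+C/\Lambda.
\]
We have
$v^*J\Pi_{\le\ell+r}J\Pi_\ell v=\beta_\ell^2-(\Pi_{>\ell+r}Jv)^*J\Pi_\ell v$.
Also, $\sum5^\ell\alpha_\ell^2\le\frac14\sum5^\ell\beta_\ell^2$ and
$\sum\beta_\ell^2=1$. It follows that
\[
 \re v^*JYv
 \ge\sum_\ell5^\ell\bigl(\beta_\ell^2-\beta_\ell(\alpha_\ell+\xi')\bigr)
 \ge\sum_\ell5^\ell\bigl(\tfrac12\beta_\ell^2-\alpha_\ell^2-\xi'^2\bigr)
 \ge\tfrac54-5^{m+1}\xi'^2.
\]
Replacing $J$ by $J_x$ changes the left side by at most $2\xi\|Y\|$. Since
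$\delta$ is small, there is a constant $c_1\le1$ such that
\begin{equation}\label{eq:positive}
 \xi\le c_1\quad\Longrightarrow\quad\re v^*J_xYv\ge1.
\end{equation}

Put $a=c_1b/(1+5^{m+1})$ and $T'=T+aY$. If $\|(T'-z)v\|<a$, then $\xi\le c_1$.
But \eqref{eq:positive} then gives $\re v^*J_x(T'-z)v\ge a$, a contradiction.
Thus $\|(z-T')^{-1}\|\le1/a$ when $\re z\in2\delta\mathbb Z$. A Neumann series
gives $\|(z-T')^{-1}\|\le2/a$ outside $\Omega=\Omega(2\delta,a/2)$.

Apply Lemma~\ref{lem:perturb} with $T_0=T+aJ$ and $V=a(Y-J)$. The numerical
range of each block of $T_0$ lies in $\Omega$, at distance at least $a/2$ from
the boundary. Hence $\Delta_z^2\succeq a/2$ and we may take $w=C$. It follows
that $K_\Omega(T')\le CL$. Composing $S$ with the similarity from
Lemma~\ref{lem:paulsen} gives the required model. By \eqref{eq:firstcost}, the
error has increased by at most $Ca\Lambda^3\delta^{-2/3}\le C\Lambda^3\delta$.
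\end{proof}

\section{Widening the gaps}\label{sec:widen}

From now on we use only perturbations of height at most zero. There need not be
such a perturbation with $\re(JY)$ positive definite. A weaker inequality is
always available, and it suffices when a gap is already present.

\subsection{A sectorial perturbation}

\begin{lemma}[A triangular substitute for $J$]\label{lem:sector}
There is a constant $c_2\le1$ with the following property. Given the levels,
a Hermitian unitary $J$ and $0<\tau<1$, there is a contraction $Y$ of height at
most zero such that, for all $v$,
\begin{equation}\label{eq:sector}
 \tfrac12\tau^2\|v\|^2+\re v^*JYv\ge c_2\bigl(|\im v^*JYv|+\tau|v^*Jv|\bigr).
\end{equation}
\end{lemma}
\begin{proof}
We need the four matrices
$\tau^2/2+\re(JY)\pm c_2\im(JY)\pm c_2\tau J$ to be positive semidefinite. Pair
them with four positive semidefinite matrices whose sum $\rho$ has trace one.
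By the minimax theorem, it suffices to make the sum of the pairings nonnegative
with a $Y$ that may depend on these four matrices. The sum has the form
\[
 \tfrac12\tau^2+\re\tr(MY)+c_2\tau\tr(\omega J),\qquad M=(\rho+i\sigma)J,
\]
where $\sigma,\omega$ are Hermitian, $\pm\sigma\preceq c_2\rho$ and
$\pm\omega\preceq\rho$. Put $\Sigma=\rho^{1/2}J\rho^{1/2}$, so that
$|\tr(\omega J)|\le\|\Sigma\|_1$. Let $\eta\in[0,2]$ be the maximum of
$\re\tr(MY)$ over contractions of height at most zero. We shall prove that
\begin{equation}\label{eq:sigma}
 \|\Sigma\|_1\le C\sqrt\eta
\end{equation}
whenever $c_2\le1/(4m+2)$, with $C$ independent of $c_2$. This is sufficient,
because $\tau^2/2+\eta\ge c_2C\tau\sqrt\eta$ once $c_2C\le1$.

Testing with $Y=\Pi_iY\Pi_l$ shows that $\|\Pi_lM\Pi_i\|_1\le\eta$ for
$i\le l$. Thus $M=M_1+N$, where $\|M_1\|_1\le m^2\eta$ and $N^m=0$.

Fix $j\ge0$, put $p=s_{j+1}(\rho)$, and take any $q>s_{j+1}(M_1)$. Write
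$t=\sqrt{q(p+q)}$. Let $P$ project onto the orthogonal complement of $j$
leading eigenvectors of $\rho$. Remove the $j$ leading terms of the singular
value decomposition of $M_1$, and call the result $M_1'$. The matrix
\[
 N'=P(\rho+i\sigma)PJ-M_1'
\]
differs from $N$ in rank at most $3j$. Hence $(N')^m$ has rank at most $3mj$.
Define
\[
 \tilde\rho=P\rho P+q,\qquad
 \tilde\Sigma=\tilde\rho^{1/2}J\tilde\rho^{1/2},\qquad
 \tilde N=\tilde\rho^{-1/2}N'\tilde\rho^{1/2}.
\]
Since $N'=(\tilde\rho+iP\sigma P)J-(M_1'+qJ)$ and
$q\preceq\tilde\rho\preceq p+q$, we have
\[
 \tilde N=\tilde\Sigma+Z\tilde\Sigma+E,\qquad\|Z\|\le c_2,\quad\|E\|\le2t.
\]
Let $\mathcal K=\ker\tilde N^m$, and let $N_0$ be the restriction of $\tilde N$
to this invariant subspace. Let $s$ be the norm of $\tilde\Sigma$ as a map from
$\mathcal K$ into $\mathbb C^n$. On $\mathcal K$, the difference
$\tilde N-\tilde\Sigma$ has norm at most $c_2s+2t$. As $\tilde\Sigma$ is
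Hermitian, $\|\im N_0\|\le c_2s+2t$.

The flag of the subspaces $\ker N_0^i$ makes $N_0$ strictly block triangular,
with at most $m$ blocks. Each of its block superdiagonals is $2i$ times the
corresponding superdiagonal of $\im N_0$. Therefore
$\|N_0\|\le2m\|\im N_0\|$, and
\[
 s\le(2m+1)(c_2s+2t).
\]
It follows that $s\le Ct$. Since $\mathcal K$ has codimension at most $3mj$, we
obtain $s_{3mj+1}(\tilde\Sigma)\le Ct$. Moreover,
$\|\tilde\rho^{1/2}-P\rho^{1/2}\|\le\sqrt q$ gives
$\|\tilde\Sigma-P\Sigma P\|\le2t$, and $\Sigma-P\Sigma P$ has rank at most
$2j$. Letting $q$ decrease to $s_{j+1}(M_1)$ yields
\[
 s_{(3m+2)j+1}(\Sigma)\le
 C\sqrt{s_{j+1}(M_1)\bigl(s_{j+1}(\rho)+s_{j+1}(M_1)\bigr)}.
\]
Sum over $j$ and use the Cauchy--Schwarz inequality. The result is
$\|\Sigma\|_1\le C\sqrt{\|M_1\|_1(1+\|M_1\|_1)}$, which proves \eqref{eq:sigma}.
\end{proof}

\subsection{Changing the model}

The term $\tau|v^*Jv|$ in \eqref{eq:sector} will widen a gap by a factor of
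order $1/\tau$. The bound on the imaginary part keeps the cost of the new
similarity at the same order. For each line we use indefinite Lyapunov forms,
as in the classical theory of dichotomies~\cite{dk}.

\begin{proposition}[One widening step]\label{prop:widen}
There is a constant $c_3$ with the following property. Suppose that an
$(h,g)$-model has error at most one and condition less than $\delta^{-3}$,
where $\delta\le h\le1$ and $0<\gamma=g/h\le c_3$. Then there is a
$(2h,\frac12c_2\gamma^{-1/6}g)$-model whose error is larger by at most
$C\Lambda h$, and whose condition is larger by a factor of at most
$CL\gamma^{-1/6}$.
\end{proposition}
\begin{proof}
Let $(S,T)$ be the model, with alternating sign matrix $J$. Put
\[
 \tau=\gamma^{1/6},\qquad a=g/\tau^2,\qquad g_1=c_2g/\tau.
\]
For small $c_3$ we have $g_1\le a\le h/4$. Take $Y$ from
Lemma~\ref{lem:sector}. By \eqref{eq:height}, replacing $T$ by $T+aY$ adds at
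most $C\Lambda h$ to the error. It remains to separate $T+aY$.

For $x=kh$ with $k$ even, let $P_x$ project onto the blocks $k-1$ and $k$. These
projections commute with $T$ and $J$, and they sum to $I$. Put $Y_x=P_xYP_x$.

\paragraph{Splitting at one line.}
Work on the range of $P_x$, and define
\[
 M=T-x+aY_x,\qquad N=J(\re T-x),\qquad G=g+aJY_x,\qquad D=\re(JM).
\]
Here $N$ commutes with $J$, $g\preceq N\preceq h$, and $D=(N-g)+\re G$.
Multiplying \eqref{eq:sector} by $a$ gives
\begin{equation}\label{eq:dissipation}
 v^*Dv\ge\re v^*Gv\ge\tfrac12g\|v\|^2+c_2|\im v^*Gv|+g_1|v^*Jv|.
\end{equation}
Thus $G=(\re G)^{1/2}Z(\re G)^{1/2}$ with $\|Z\|\le C$. Since $\|G\|\le2a$,
\[
 \|Gv\|^2\le Ca\,v^*Dv,\qquad\|v\|^2\le2g^{-1}v^*Dv.
\]
Now $\re v^*Mv=v^*J(N-g)v+\re v^*JGv$. The first term has modulus at most
$v^*Dv$, and the second at most $C\tau^{-1}v^*Dv$. For $\theta=c\tau$ with $c$
small, both matrices $\re((J\pm\theta)M)=D\pm\theta\re M$ are therefore
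positive definite.

Since $D$ is positive definite, $M$ has no eigenvalue on the imaginary axis.
Let $\mathcal V_+$ and $\mathcal V_-$ be its spectral subspaces for the right
and left half-planes. For $v\in\mathcal V_+$, the quadratic form of $J-\theta$
decreases to zero along $e^{-tM}v$. Hence $v^*Jv\ge\theta\|v\|^2$. In the same
way, $v^*Jv\le-\theta\|v\|^2$ on $\mathcal V_-$. Write $[v]=|v^*Jv|$ on either
subspace. If $v=v_++v_-$ with $v_\pm\in\mathcal V_\pm$, then
\[
 [v_+]+[v_-]=\re v^*J(v_+-v_-)
 \le\|v\|\sqrt{2\theta^{-1}([v_+]+[v_-])}.
\]
Consequently
\begin{equation}\label{eq:cone}
 \tfrac12\theta\|v\|^2\le[v_+]+[v_-]\le2\theta^{-1}\|v\|^2.
\end{equation}
By \eqref{eq:dissipation}, the functions $e^{-2g_1t}[e^{\pm tM}v_\pm]$ are
nondecreasing. Define a positive definite matrix $H_x$ by
\[
 v^*H_xv=h\int_0^\infty e^{-3ht}\bigl([e^{tM}v_+]+[e^{-tM}v_-]\bigr)\,dt.
\]
We have $\|\re M\|\le5h/4$, so $\|e^{\pm tM}\|\le e^{5ht/4}$. Applying
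\eqref{eq:cone} to $e^{\pm tM}v$ for the upper bound, and to $v$ for the lower
bound, gives
\[
 \theta/6\preceq H_x\preceq8/\theta.
\]
The subspaces $\mathcal V_\pm$ are orthogonal for $H_x$. On $\mathcal V_\pm$,
the map $e^{\pm tM}$ multiplies the squared $H_x$-norm by a factor between
$e^{2g_1t}$ and $e^{3ht}$. In this inner product the real part of $\pm M$ on
$\mathcal V_\pm$ thus lies between $g_1$ and $3h/2$.

\paragraph{The coupling between different lines.}
Let $H=\bigoplus_xH_x$, so that $\kappa_2(H^{1/2})\le C/\tau$. Write
$H^{1/2}(T+aY)H^{-1/2}=T_0+V$, where
\[
 T_0=H^{1/2}\Bigl(T+a\sum_xY_x\Bigr)H^{-1/2}.
\]
Then $\|V\|\le Ca/\tau$ and $P_xVP_x=0$ for every $x$. On the range of $P_x$,
the matrix $T_0$ is the orthogonal sum of two blocks. Their real parts lie in
$[x+g_1,x+3h/2]$ and $[x-3h/2,x-g_1]$. All these blocks have numerical range in
$\Omega=\Omega(2h,g_1/2)$.

Let $z\notin\Omega$, so that $|\re z-x|\le g_1/2$ for some $x\in2h\mathbb Z$.
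The matrix $\Delta_z^2$ of Lemma~\ref{lem:perturb} is at least $g_1/2$ on the
range of $P_x$ and at least $h/4$ on its complement. Since $P_xVP_x=0$,
\[
 \|\Delta_z^{-1}V\Delta_z^{-1}\|\le\frac{Ca}{\tau\sqrt{g_1h}}
 \le C\gamma^{1/2}\tau^{-5/2}=C\gamma^{1/12}\le\frac12
\]
for small $c_3$. Also, $\|\Delta_z(z-T_0)^{-1}\Delta_z\|\le1$. A Neumann series
shows that $z-T_0-V$ is invertible and that
$\|\Delta_z(z-T_0-V)^{-1}\Delta_z\|\le2$.

The eigenvalues of $T$ have modulus at most two, so $\|\re T\|\le3$. The
spectra of $T_0$ and $T_0+V$ therefore lie in $|\re z|\le4$.
Lemma~\ref{lem:perturb} applies with $w=1$ and gives $K_\Omega(T_0+V)\le CL$.
Composing $SH^{-1/2}$ with the similarity from Lemma~\ref{lem:paulsen}
completes the proof.
\end{proof}

\section{Contraction of the strips and proof of the main theorem}
\label{sec:final}

The last stage costs a large power of $h/g$, depending on $m$. We use it only
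after the widening steps have made $h/g$ a very small power of $1/\delta$.

\subsection{The Sylvester equation}

We need a bound that does not grow with the number of strips. Bhatia, Davis and
McIntosh~\cite{bdm} showed that there is $\varphi\in L^1(\mathbb R^2)$ with
$\int\varphi(s,t)e^{i(sx+ty)}\,ds\,dt=1/(x+iy)$ for $x^2+y^2\ge1$. We use their
method for blocks that are far apart.

\begin{lemma}[Removing off-diagonal blocks]\label{lem:sylvester}
Let $T$ be $(h,g)$-separated with $g>0$. The map $X\mapsto TX-XT$ is invertible
on the matrices with zero diagonal blocks. With respect to the operator norm,
its inverse has norm at most $C/g$.
\end{lemma}
\begin{proof}
The equation $TX-XT=V$ splits into the equations
$T_kX_{kl}-X_{kl}T_l=V_{kl}$. For $k>l$, the unique solution is
$\int_0^\infty e^{-tT_k}V_{kl}e^{tT_l}\,dt$, which has norm at most
$\|V\|/(2g)$. The case $k<l$ is similar. Hence each block diagonal of $X$ has
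norm at most $\|V\|/(2g)$. Fix an integer $j_0\ge2\|\varphi\|_1$. The diagonals
with $|k-l|<j_0$ contribute at most $j_0\|V\|/g$.

The remaining part of $V$ has norm at most $2j_0\|V\|$. It lies in the space
$\mathcal F$ of matrices supported on the blocks with $|k-l|\ge j_0$. Write
$T=Z+N$, where $Z=\bigoplus((k+\frac12)h+i\im T_k)$ is normal and
$\|N\|\le h/2$. On $\mathcal F$, the commutator with $Z$ has the inverse
\[
 V\mapsto\frac1{j_0h}\int\varphi(s,t)\,U_{s,t}VU_{s,t}^*\,ds\,dt,
 \qquad U_{s,t}=\exp\Bigl(\frac{i(s\re Z+t\im Z)}{j_0h}\Bigr),
\]
as one checks in an eigenbasis of $Z$. This inverse has norm at most $1/(2h)$.
The commutator with $N$ preserves $\mathcal F$ and has norm at most $h$. By a
Neumann series, the inverse of the commutator with $T$ on $\mathcal F$ has norm
at most $1/h\le1/g$.
\end{proof}

\subsection{From strips to lines}

\begin{proposition}[Contraction to a normal matrix]\label{prop:contract}
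There is a constant $\beta$, depending only on $m$, with the following
property. Let $(S,T)$ be an $(h,g)$-model with $g>0$ and
$(h/g)^{2\beta}\kappa_2(S)<\delta^{-3}$. Then there is an $(h,h/2)$-model with
condition at most $(h/g)^{2\beta}\kappa_2(S)$, whose error is larger by at most
$m^4\Lambda h$.
\end{proposition}
\begin{proof}
Keep the block decomposition of $T$ fixed. Consider those $u\in[g,h/2]$ for
which there is an $(h,u)$-model $(S',T')$ with this decomposition such that
\begin{equation}\label{eq:continuity}
 \begin{gathered}
 \|S'\|\le(u/g)^\beta\|S\|,\qquad\|S'^{-1}\|\le(u/g)^\beta\|S^{-1}\|,\\
 \|S'T'S'^{-1}-STS^{-1}\|\le2m^4\Lambda(u-g).
 \end{gathered}
\end{equation}
This set contains $g$ and is closed by compactness. Let $u$ be its largest
element, and suppose that $w=h/2-u>0$.

Let $N=\re T'-\bigoplus(k+\frac12)h$. This matrix is block diagonal, and
$\|N\|\le w$. Since $\kappa_2(S')<\delta^{-3}$, the levels of $S'$ are defined.
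Using these levels, put
\[
 Y=-\frac1w\Bigl(\sum_i\Pi_iN\Pi_i+2\sum_{i<j}\Pi_iN\Pi_j\Bigr).
\]
Then $\re Y=-N/w$, $\|Y\|\le m^2$, and $Y$ has height at most zero. Thus
$\|S'YS'^{-1}\|\le m^4\Lambda$.

By Lemma~\ref{lem:sylvester} and the inverse function theorem, for small $s>0$
we can write
\[
 T'+sY=(I+X_s)T''(I+X_s)^{-1}.
\]
Here $X_s$ has zero diagonal blocks and $\|X_s\|\le C_1s/u+O(s^2)$. The matrix
$T''$ is block diagonal and equals the block diagonal part of $T'+sY$ up to
$O(s^2)$. The constants in these remainders may depend on $T'$, but $C_1$
depends only on $m$. It follows that
\[
 \re T''-\bigoplus(k+\tfrac12)h=(1-s/w)N+O(s^2).
\]
For small $s$, the matrix $T''$ is therefore $(h,u+s/2)$-separated. Take
$\beta=2C_1+1$. Then $\|(I+X_s)^{\pm1}\|\le(1+s/(2u))^\beta$ for small $s$. The
model $(S'(I+X_s),T'')$ satisfies \eqref{eq:continuity} with $u+s/2$ in place
of $u$. This contradicts maximality, so $u=h/2$.
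\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $m$, take $\beta$ from Proposition~\ref{prop:contract}. Choose an integer
$q$, depending only on $m$, with $2\beta(5/6)^q\le3/m$.

\paragraph{The sequence of models.}
Start from the model of Proposition~\ref{prop:first}, and apply
Proposition~\ref{prop:widen} $q$ times. After $j$ steps, the width $h_j$ and the
relative gap $\gamma_j=g_j/h_j$ satisfy
\[
 h_j=2^{j+1}\delta,\qquad\gamma_0=\tfrac12c_0\delta^{2/3},\qquad
 \gamma_{j+1}=\tfrac14c_2\gamma_j^{5/6}.
\]
For $j\le q$, the number $\gamma_j$ is thus a constant multiple of
$\delta^{(2/3)(5/6)^j}$. The product of the costs telescopes:
\[
 \prod_{i<j}\gamma_i^{-1/6}=(4/c_2)^j\,\gamma_j/\gamma_0\le C\delta^{-2/3}.
\]
Inductively, each model has error at most $C\Lambda^3\delta$ and condition at
most $CL^{q+3}\delta^{-8/3}$. Since $m\ge20$, all the hypotheses of
Proposition~\ref{prop:widen} hold at every step when $\delta$ is small.

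Our choice of $q$ gives $\gamma_q^{-2\beta}\le C\delta^{-2/m}$. For small
$\delta$,
\[
 CL^{q+3}\delta^{-8/3}\gamma_q^{-2\beta}\le\delta^{-8/3-3/m}<\delta^{-3}.
\]
Proposition~\ref{prop:contract} now gives a model $(S,T)$ with $T$ normal. The
matrix $B=STS^{-1}$ satisfies
\begin{equation}\label{eq:result}
 \|A-B\|\le C\Lambda^3\delta\le\delta^{1-12/m},\qquad
 \kappa_V(B)\le\delta^{-8/3-3/m}.
\end{equation}
These bounds hold for all $\delta\le\delta_0(m)$, independently of $n$ and $A$.

\paragraph{Choice of parameters.}
Given $\varepsilon>0$, choose $m\ge20$ such that
\[
 \frac{8/3+3/m}{1-12/m}\le\frac83+\varepsilon.
\]
Let $\delta_*\in(0,1)$ be the tolerance in the theorem. Apply
\eqref{eq:result} with $\delta=\min\{\delta_0(m),\delta_*^{1/(1-12/m)}\}$. Then
$\|A-B\|\le\delta_*$ and
$\kappa_V(B)\le\delta_0(m)^{-3}\delta_*^{-8/3-\varepsilon}$.
\end{proof}

\end{document}
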